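\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\scon}{\leftrightarrow}
\newcommand{\Pred}{\mathit{Pred}}
\newcommand{\Rep}{\mathit{Rep}}
\newcommand{\Ent}{\mathit{Ent}}
\newcommand{\Do}{D^{\circ}}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\dectree}{\mathcal{T}}
\newcommand{\List}{\mathcal{L}}

\begin{document}

\title{\bf $k$-Fault-Tolerant Strong Connectivity Oracles\\
with Near-Linear Space and Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of preprocessing a directed graph with $n$ vertices, so that we can
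decide whether two given vertices remain strongly connected after at most $k$ given vertices fail.
For $k=2$ we obtain an oracle with $O(n\log n)$ space and $O(1)$ query time. This improves the
$O(n\sqrt m)$ space and $O(\sqrt m)$ query time of Georgiadis, Kosinas, and Tsokaktsis for
graphs with $m$ edges. For arbitrary $k$ we obtain $2^{O(k^2)}n\log^{2k+1}n$ space and
$2^{O(k^2)}$ query time. Thus, near-linear space and constant query time can be achieved
together for every fixed number of failures. The main ingredient is a single-source
reachability oracle for $k$ failures with $2^{O(k^2)}n\log^{2k}n$ space and $2^{O(k^2)}$ query
time. All our oracles are deterministic and can be constructed in $2^{O(k^2)}n^{O(1)}$ time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the fault-tolerant (or sensitivity) model, a graph is preprocessed once, and every query
names a few vertices or edges that are temporarily unavailable. For undirected graphs,
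connectivity in this model is well understood. Directed graphs (digraphs) are much harder to
compress: even without failures, answering all reachability queries on $n$ vertices may require
$\Omega(n^2)$ bits. This obstacle does not apply to strong connectivity, which is an equivalence
relation, nor to reachability from a fixed source. Hence, these are the two basic directed
problems for which one can hope for small and fast fault-tolerant data structures (oracles).

\begin{definition}[FT-SC-O and FT-SSR-O]
Let $G=(V,E)$ be a digraph. A $k$-fault-tolerant strong-connectivity oracle ($k$-FT-SC-O)
receives a set $F\subseteq V$ with $|F|\le k$ and vertices $x,y\notin F$, and reports whether
$x$ and $y$ are strongly connected in $G-F$. A $k$-fault-tolerant single-source reachability
oracle ($k$-FT-SSR-O) with source $s$ receives such a set $F$ and a vertex $t\notin F$, and
reports whether $s$ reaches $t$ in $G-F$.
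\end{definition}

We are interested in the size of an oracle and in its query time. Georgiadis, Kosinas, and
Tsokaktsis~\cite{GKT23} studied the trade-off between the two for $2$-FT-SC oracles. Their
bounds are close to optimal for graphs of bounded treewidth, but for general graphs both are off
by polynomial factors. Here we show that no such trade-off is needed, for any digraph and any
fixed $k$.

\subsection{Related work}

\paragraph*{Strong connectivity oracles.}
For one failure, linear space and constant query time were achieved by Georgiadis, Italiano, and
Parotsidis~\cite{GIP20}. For two failures, the main theorem of~\cite{GKT23} gives $O(nh)$ space
and $O(h)$ query time, where $h$ is the height of an SCC-tree~\cite{Lac13} of the graph. One can
achieve $h=O(\log n)$ for bounded treewidth and $h=O(\sqrt n)$ for planar graphs, but in general
$h$ may be $\Omega(n)$. A refinement in the same paper gives $O(n\sqrt m)$ space and
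$O(\sqrt m)$ query time for every digraph with $m$ edges.

For larger $k$, Baswana, Choudhary, and Roditty~\cite{BCR19} list all strongly connected
components in $O(2^kn\log^2n)$ time using $O(2^kn^2)$ space. The Monte Carlo oracle of van den
Brand and Saranurak~\cite{BS19} answers arbitrary reachability queries in time polynomial in
$k$, also with quadratic space. Very recently, Anand, Saranurak, and Wang~\cite{ASW26} obtained
a Monte Carlo oracle with $2^{\mathrm{poly}(k)}n^{1+o(1)}$ space and
$2^{\mathrm{poly}(k)}n^{o(1)}$ query time for the \emph{global} problem, which asks whether the
whole graph remains strongly connected after $k$ edge failures. The global problem reduces to
the pairwise problem that we study (see Corollary~\ref{cor:edges}).

\paragraph*{Single-source reachability oracles.}
A dominator tree is an optimal $1$-FT-SSR-O, and Choudhary~\cite{Cho16} achieved linear space
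and constant query time for $k=2$. When both the source and the target are fixed, Ahi et
al.~\cite{ACPPS25} handle $k$ edge failures with $2^{\mathrm{poly}(k)}n\log n$ space and
$2^{\mathrm{poly}(k)}\log n$ query time. For $k\ge3$, we are not aware of any earlier
$k$-FT-SSR-O or $k$-FT-SC-O with near-linear space and polylogarithmic query time.

\paragraph*{Preservers.}
A preserver is a subgraph that gives the same answers as the input graph under every admissible
set of failures. Baswana, Choudhary, and Roditty~\cite{BCR18} showed that $2^kn$ edges suffice
to preserve single-source reachability. Hoppenworth, Saranurak, and Wang~\cite{HSW25} showed
that $O(k4^kn\log n)$ edges suffice to preserve the strongly connected components under $k$ edge
failures, and Lee and Fan~\cite{LF26} proved that $\Omega(n\log n)$ edges may be necessary
already for $k=2$. A preserver takes little space, but answering a query requires traversing it.

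\subsection{Our contribution}

Our first result removes the dependence on $h$ and $m$ from the bounds of~\cite{GKT23}.

\begin{theorem}
\label{thm:two}
Every digraph with $n$ vertices has a $2$-FT-SC oracle of size $O(n\log n)$ with $O(1)$ query
time. The oracle can be constructed in polynomial time.
\end{theorem}

Our main result covers any number of failures.

\begin{theorem}
\label{thm:main}
For every $k\ge1$, every digraph with $n$ vertices has a $k$-FT-SC oracle of size
$2^{O(k^2)}n\log^{2k+1}n$ with $2^{O(k^2)}$ worst-case query time. The oracle is deterministic
and can be constructed in $2^{O(k^2)}n^{O(1)}$ time.
\end{theorem}

Both theorems use a reduction to single-source reachability, given in Section~\ref{sec:tree}.
For $k=2$ we combine it with the oracle of~\cite{Cho16}. For larger $k$ we need the following
result, which is proved in Section~\ref{sec:ssr} and accounts for most of the work.

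\begin{theorem}
\label{thm:ssr}
For every $k\ge1$, every digraph with $n$ vertices and a source $s$ has a $k$-FT-SSR oracle of
size $2^{O(k^2)}n\log^{2k}n$ with $2^{O(k^2)}$ worst-case query time. The oracle is
deterministic and can be constructed in $2^{O(k^2)}n^{O(1)}$ time.
\end{theorem}

Since $\log^{2k}n\le 2^{k^2+(\log\log n)^2}$, the space in the last two theorems is
$2^{O(k^2)}n^{1+o(1)}$, where the $o(1)$ term does not depend on $k$. We also obtain the
following for edge failures.

\begin{corollary}
\label{cor:edges}
There is a deterministic oracle of size $2^{O(k^2)}n\log^{2k+2}n$ which, given a set $F$ of at
most $k$ edges, decides in $2^{O(k^2)}$ time whether two given vertices are strongly connected
in $G-F$, and whether $G-F$ is strongly connected. For fixed $k$, it can be constructed in
polynomial time.
\end{corollary}

Indeed, we take the preserver of~\cite{HSW25} with $O(k4^kn\log n)$ edges, which can be found in
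$n^{O(k)}$ time, subdivide its edges, and apply Theorem~\ref{thm:main}. For the second type of
query, note that $G-F$ is strongly connected if and only if $G$ is strongly connected and the
ends of every edge in $F$ are strongly connected in $G-F$. For fixed $k$, this improves the
space of the strong connectivity oracle of~\cite{ASW26} to $n\log^{O(1)}n$ and its query time to
$O(1)$, without randomization.

\paragraph*{Techniques.}
We prove Theorem~\ref{thm:ssr} by induction on the number of failures. Suppose that a small set
of vertices separates one part of the graph from another in one direction, and that neither part
contains all the failures. We would like to query the two parts separately, but there may be
many edges between them in the other direction. We therefore strengthen the query: its answer is
a short list of points where paths enter a part, chosen so that it remains sufficient whichever
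vertices fail in the other part. The task is then to store few separations, so that one of them
splits the failures of every nontrivial query.

We build on several earlier ideas. Lemma~\ref{lem:separator} is a version for vertex failures of
the balanced unbreakable sets and candidate lists of~\cite{HSW25}, whose hierarchy
follows~\cite{LPS25}; see also~\cite{LF26} for $k=2$. What we add in Section~\ref{sec:tree} is a
way to answer a query at a single node of the decomposition. The bound $2^k$ in
Lemma~\ref{lem:rep} is due to~\cite{BCR18}; we give a different proof because we need an
additional consistency property. The chains in Section~\ref{sec:chain} are a directed form of
the tight separator sequences of Lokshtanov and Ramanujan~\cite{LR12}. Finally, enlarging the
source until all small cuts have small sink sides, and covering those by important separators,
is the approach of~\cite{ASW26}. There the covers are built recursively, and their overlap
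multiplies from level to level. In Section~\ref{sec:rooted} we define every level on the whole
graph, which keeps the overlap bounded.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $1\le k\le n$, logarithms are binary, and $\log n$ is taken to be at least $1$.
Let $H$ be a digraph. We write $H^R$ for its reverse, $H[Q]$ for the subgraph induced by $Q$,
and $x\scon y$ if $x$ and $y$ lie in the same strongly connected component (SCC). For
$x\notin F$, let $\Pred_H(x,F)$ be the set of vertices that reach $x$ in $H-F$, including $x$.
We omit the subscript when $H$ is clear. For a vertex set $Y$, let $\partial Y$ be the set of
vertices outside $Y$ that have an edge into $Y$. If $Y=\Pred(x,F)$, then $\partial Y\subseteq F$
and $Y=\Pred(x,\partial Y)$.

For $Q\subseteq V(H)$, the \emph{shortcut graph} $H\sh{Q}$ has vertex set $Q$, and has an edge
$(u,v)$ whenever $H$ has a $u\to v$ path with no internal vertex in $Q$. For every
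$F\subseteq Q$, reachability between vertices of $Q\setminus F$ is the same in $H-F$ and in
$H\sh{Q}-F$.

\paragraph*{Auxiliary data structures.}
We work on a word RAM whose words have $w\ge\log n$ bits and can hold a vertex name or an
address. Space is measured in words. Each of the following structures has linear size and a
deterministic polynomial-time construction.
\begin{description}
\item[Dictionaries.] A static set supports lookups in $O(1)$ time~\cite{HMP01}. We use this
implicitly whenever we attach data to the vertices of a set.
\item[Nearest common ancestors.] A rooted tree supports nearest common ancestor (nca) queries in
$O(1)$ time~\cite{HT84}.
\item[Fusion trees.] A set of $N$ integers supports predecessor and successor queries in
$O(1+\log N/\log w)$ time~\cite{FW93,PT14}.
\item[Oracles for few failures.] There is a $1$-FT-SC-O~\cite{GIP20} and a
$2$-FT-SSR-O~\cite{Cho16} of size $O(n)$ with $O(1)$ query time. We use these only for
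Theorem~\ref{thm:two}.
\end{description}

\subsection{Closest cuts}

Fix a digraph $H$ with $n$ vertices and a nonempty set $S\subseteq V(H)$. A \emph{cut} (for $S$)
is any set $C\subseteq V(H)\setminus S$ with $|C|\le k$. Let $D_S(C)$ be the set of vertices
that are not reachable from $S$ in $H-C$, including $C$, and let $\Do_S(C)=D_S(C)\setminus C$.
The \emph{region} of $C$ is
\[
R_S(C)=\{x\in\Do_S(C) : \partial\Pred(x,C)=C\}.
\]
The following two facts are immediate from the definitions. In the second, $C$ is a cut for $S'$.
\begin{equation}
\label{eq:mono}
B\subseteq D_S(C)\ \Longrightarrow\ D_S(B)\subseteq D_S(C),
\qquad\qquad
S\subseteq S'\ \Longrightarrow\ R_{S'}(C)\subseteq R_S(C).
\end{equation}
Following~\cite{KW20}, we call a cut $C$ \emph{closest} if there is no other cut $C'$ with
$|C'|\le|C|$ and $C\subseteq D_S(C')$.

For $x\notin S$, an $S$--$x$ \emph{separator} is a cut $C$ with $x\in\Do_S(C)$. It is
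\emph{important} if it is inclusion-minimal and no $S$--$x$ separator $C'$ has $|C'|\le|C|$ and
$\Pred(x,C)\subsetneq\Pred(x,C')$. There are at most $4^k$ important $S$--$x$ separators, and
they can be listed in $4^kn^{O(1)}$ time (see~\cite{CLL09}, and~\cite{CHM13} for digraphs).

\begin{lemma}
\label{lem:closest}
The following hold.
\begin{enumerate}[(a)]
\item If $C$ is closest and $C'\subseteq C$, then $C'$ is closest and $D_S(C')\cap C=C'$.
\item For every cut $B$ there is a closest cut $C$ with $R_S(B)\subseteq R_S(C)$ and
$C\cap\Do_S(B)=\emptyset$.
\item Let $Y=\Pred(x,F)$, where $|F|\le k$ and $Y\cup F$ is disjoint from $S$. Then there is a
closest cut $C$ with $x\in R_S(C)$ and $C\cap Y=\emptyset$.
\item Every vertex lies in the regions of at most $4^k$ closest cuts. The closest cuts with
nonempty regions can be listed in $4^kn^{O(1)}$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
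(a) Suppose that $C'\subseteq D_S(C'')$ and $|C''|\le|C'|$. Then $C^*=C''\cup(C\setminus C')$
satisfies $C\subseteq D_S(C^*)$ and $|C^*|\le|C|$. So $C^*=C$, which forces $C''=C'$. If some
$c\in C\setminus C'$ were in $D_S(C')$, then we would have $C\subseteq D_S(C\setminus\{c\})$,
which is impossible.

(b) Among the cuts $C$ with $B\subseteq D_S(C)$, choose one of minimum size and, subject to
this, with $D_S(C)$ largest. By minimality, every $c\in C$ lies on a path $\pi_c$ from $S$ to
$B$ that meets $C$ only in $c$ and meets $B$ only in its last vertex. Hence
$C\cap\Do_S(B)=\emptyset$. It also follows that a minimum cut of this kind is determined by
$D_S(C)$: it consists of the vertices of $D_S(C)$ that have an in-neighbor outside $D_S(C)$.
Now let $C\subseteq D_S(C')$ and $|C'|\le|C|$. By~\eqref{eq:mono} and the choice of $C$, the cut
$C'$ is also of minimum size and has $D_S(C')=D_S(C)$. So $C'=C$, and $C$ is closest. Finally,
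let $x\in R_S(B)$. The set $\Pred(x,B)\subseteq\Do_S(B)$ avoids $C$, so $x\in\Do_S(C)$.
Extending $\pi_c$ to $x$ through $\Pred(x,B)$ shows that $c\in\partial\Pred(x,C)$ for every
$c\in C$.

(c) Apply (b) to $B=\partial Y$, for which $x\in R_S(B)$ and $Y\subseteq\Do_S(B)$.

(d) Let $C$ be closest and $x\in R_S(C)$. By (a), every $c\in C$ is reachable from $S$ in
$H-(C\setminus\{c\})$. It also has an edge into $\Pred(x,C)$, so $C$ is a minimal $S$--$x$
separator. If a separator $C'$ has $\Pred(x,C)\subsetneq\Pred(x,C')$, then
$C\subseteq C'\cup\Pred(x,C')\subseteq D_S(C')$, and so $|C'|>|C|$. Thus $C$ is important. To
list the closest cuts, we list the important separators for every $x$ and test each of them with
at most $k$ minimum cut computations.
\end{proof}

\begin{lemma}
\label{lem:layers}
Let $C$ be a closest cut. The regions $R_S(C')$ with $C'\subseteq C$ partition $\Do_S(C)$. An
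edge that enters such a region $R_S(C')$ starts in $C'$ or in a region $R_S(C'')$ with
$C''\subsetneq C'$.
\end{lemma}
\begin{proof}
For $x\in\Do_S(C)$ let $C_x=\partial\Pred(x,C)$. Then $C_x\subseteq C$ and $x\in R_S(C_x)$.
Conversely, let $x\in R_S(C')$ with $C'\subseteq C$. By Lemma~\ref{lem:closest}(a), the set
$\Pred(x,C')\subseteq\Do_S(C')$ avoids $C$. So $x\in\Do_S(C)$ and $\Pred(x,C)=\Pred(x,C')$,
which gives $C_x=C'$. An in-neighbor $y$ of $x$ lies in $C'$ or in $\Pred(x,C)$, and in the
latter case $C_y\subseteq C_x$.
\end{proof}

\subsection{Consistent representatives}

The next lemma replaces a set of targets by a bounded subset. Property (ii), which is the
substitutability property familiar from discrete convex analysis~\cite{Mur03}, says that the
choices for different sets are consistent.

\begin{lemma}
\label{lem:rep}
Let $H$ be a digraph with $n$ vertices, and let $\sigma\in V(H)$. We can assign to every
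$A\subseteq V(H)$ a set $\beta_\sigma(A)\subseteq A$ of size at most $2^k$, computable in
$2^{O(k)}n^{O(1)}$ time, such that:
\begin{enumerate}[(i)]
\item If $|F|\le k$ and $\sigma$ reaches a vertex of $A$ in $H-F$, then $\sigma$ reaches a
vertex of $\beta_\sigma(A)$ in $H-F$.
\item If $A'\subseteq A$, then $\beta_\sigma(A)\cap A'\subseteq\beta_\sigma(A')$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\sigma$ reaches no vertex of $A$, let $\beta_\sigma(A)=\emptyset$. Otherwise, let $N=2^k$,
$M=n+1$, and $V(H)=\{v_1,\dots,v_n\}$. Form a network without capacities that has a sink $\tau$,
arcs $(v_{\rm in},v_{\rm out})$ and $(v_{\rm out},\tau)$ for every vertex $v$, and an arc
$(u_{\rm out},v_{\rm in})$ for every edge $(u,v)$. For a flow, let $\ell(v)$ and $z(v)$ be its
values on $(v_{\rm in},v_{\rm out})$ and $(v_{\rm out},\tau)$, respectively. An \emph{$A$-flow}
is an integral flow of value $N$ from $\sigma_{\rm in}$ to $\tau$ with $z(v)=0$ for all
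$v\notin A$. Its cost is the pair
\[
\Big(\sum_{i=1}^n M^{\ell(v_i)},\ \sum_{i=1}^n (N+1)^i z(v_i)\Big),
\]
and pairs are compared lexicographically. The second coordinate determines $z$, so all $A$-flows
of minimum cost have the same $z$. We let $\beta_\sigma(A)$ be its support. The cost is separable
and convex, so an optimal flow is found by $N$ shortest path augmentations~\cite{AMO93}, on
numbers with $2^{O(k)}n^{O(1)}$ bits.

(i) An optimal flow is acyclic, so it decomposes into simple paths $\pi_1,\dots,\pi_N$ of $H$
from $\sigma$ to $\beta_\sigma(A)$. Suppose that $H-F$ has a simple path $\rho$ from $\sigma$ to
$A$, but no path from $\sigma$ to $\beta_\sigma(A)$. Let $y_i$ be the vertex of $\pi_i$ that is
furthest along $\rho$, and number the paths so that $y_{i+1}$ does not come after $y_i$ on
$\rho$. Since $\sigma$ reaches $y_i$ in $H-F$, the path $\pi_i$ contains a vertex $f_i\in F$
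after $y_i$.

Replace the part of $\pi_i$ after $y_i$ by the part of $\rho$ after $y_i$. The new vertices were
used only by paths among $\pi_1,\dots,\pi_{i-1}$, so they raise the first coordinate of the cost
by at most $n(M-1)M^{i-1}<(M-1)M^i$. The vertex $f_i$ lowers it by $(M-1)M^{\ell(f_i)-1}$. By
optimality, $\ell(f_i)\le i$. In particular, $f_i$ occurs at most $i$ times in the sequence
$f_1,\dots,f_N$. Let $1=i_1<\dots<i_p$ be the positions where a vertex occurs for the first
time, and let $i_{p+1}=N+1$. Then $i_{q+1}\le1+i_1+\dots+i_q$ for all $q\le p$, and so
$i_{q+1}\le2^q$. As $p\le k$, we get $N+1\le2^k$, a contradiction.

(ii) Let $r\in\beta_\sigma(A)\cap A'$. Then $A'$-flows exist. Let $\varphi$ and $\varphi'$ be
optimal for $A$ and $A'$, with values $z$ and $z'$ on the arcs into $\tau$, and suppose that
$z'(r)=0$. The circulation $\varphi-\varphi'$ decomposes into simple cycles that have
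$\varphi>\varphi'$ on their forward arcs and $\varphi<\varphi'$ on their backward arcs. Let
$\Gamma$ be the unit circulation along such a cycle through $(r_{\rm out},\tau)$. The cycle
leaves $\tau$ backwards along an arc $(a_{\rm out},\tau)$ with $z'(a)>z(a)$, so $a\in A'$. Hence
$\varphi-\Gamma$ is an $A$-flow and $\varphi'+\Gamma$ is an $A'$-flow. By convexity, their total
cost is at most that of $\varphi$ and $\varphi'$. But $\varphi'+\Gamma$ costs at least as much
as $\varphi'$, and $\varphi-\Gamma$ costs strictly more than $\varphi$ because it changes $z$.
This is a contradiction.
\end{proof}

\section{Decomposition tree}
\label{sec:tree}

In this section we reduce strong connectivity queries to single-source queries. Our tree differs
from the SCC-tree of~\cite{GKT23,Lac13} in two ways. A node has a whole set of split vertices,
which makes the height logarithmic. Also, a node works with a shortcut graph rather than an
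induced subgraph, so a query need not visit its ancestors. The split vertices are supplied by
the following lemma, adapted from~\cite{HSW25}.

\begin{lemma}
\label{lem:separator}
Given a digraph $H$ with $n$ vertices, we can compute in $2^{O(k)}n^{O(1)}$ time a set
$U\subseteq V(H)$ and, for every vertex $x$, a list $\List(x)\subseteq U$ of size $O(k2^k)$,
such that:
\begin{enumerate}[(i)]
\item Every SCC of $H-U$ has at most $n/2$ vertices.
\item If $|F|\le k$ and an SCC $K$ of $H-F$ meets $U$, then some $u\in K$ belongs to $\List(x)$
for all $x\in K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $U=V(H)$, which satisfies (i). Choose $T\subseteq U$ with $|T|=\min\{|U|,3k+1\}$. In
both $H$ and $H^R$, use Lemma~\ref{lem:closest}(d) to search for a set $S\subseteq T$ of size
$k+1$, a closest cut $C$ for $S$, and a vertex $x\in R_S(C)$, such that $A=\Pred(x,C)$ contains
more than $k$ vertices of $U$. Suppose that the search succeeds. The set
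$B=V(H)\setminus(A\cup C)$ contains $S$, so it also has more than $k$ vertices of $U$. Let $Z$
be the smaller of $A$ and $B$, and replace $U$ by the smaller set $U'=(U\setminus Z)\cup C$. No
SCC of $H-C$ meets both $A$ and $B$. Hence an SCC of $H-U'$ either lies in $Z$ or avoids $U$,
and (i) is preserved. We repeat, with a new $T$, until the search fails.

At this point, Lemma~\ref{lem:closest}(c) gives the following, in both $H$ and $H^R$:
\begin{quote}
$(*)$ If $|F|\le k$ and at least $k+1$ vertices of $T\setminus F$ lie outside $\Pred(x,F)$, then
$\Pred(x,F)$ contains at most $k$ vertices of $U$.
\end{quote}
For a vertex $x$, we start with $A=U$ and perform $k$ rounds, each of which selects $\beta_x(A)$
and removes it from $A$. We do this once in $H$ and once in $H^R$. The list $\List(x)$ consists
of $T$ and all the selected vertices.

Property (ii) is clear if $K$ meets $T$. Otherwise $|T|=3k+1$, and each of the at least $2k+1$
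vertices of $T\setminus F$ either does not reach $K$ or is not reachable from $K$ in $H-F$. By
symmetry, assume that $k+1$ of them do not reach $K$. Let $x\in K$ and $u\in K\cap U$. If
$u\notin\List(x)$, then by Lemma~\ref{lem:rep}(i) each of the $k$ rounds in $H^R$ selects a new
vertex of $\Pred_H(x,F)\cap U$. Together with $u$, these vertices contradict $(*)$.
\end{proof}

The nodes of our tree $\dectree$ are subsets of $V$, and its root is $V$. At a node $Q$ we apply
Lemma~\ref{lem:separator} to $G_Q=G\sh{Q}$, and get a set $U_Q$ and lists $\List_Q(x)$. The
children of $Q$ are the vertex sets of the SCCs of $G_Q-U_Q$. Thus $\dectree$ has height at most
$\log n$, and the nodes of each depth are disjoint. Every vertex $v$ belongs to $U_Q$ for exactly
one node $Q$, which we call the \emph{home} of $v$. The nodes that contain $v$ are the ancestors
of its home. At a node $Q$ we store the following:
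\begin{itemize}
\item For every $u\in U_Q$, let $V_u=\{u\}\cup\{x\in Q: u\in\List_Q(x)\}$. We store a
$k$-FT-SSR-O with source $u$ for $G_Q[V_u]$, and one for its reverse.
\item For every child $Q'$ of $Q$, we store a $(k-1)$-FT-SC-O for $G_Q[Q']$. (A $0$-FT-SC-O is
just a table of the SCCs.)
\end{itemize}

\paragraph*{Answering a query.}
Given $x$, $y$ and $F$, we proceed as follows.
\begin{enumerate}
\item Find the deepest node $Q$ that contains $F\cup\{x,y\}$. It is the nca of the homes of
these vertices.
\item For every $u\in\List_Q(x)\setminus F$ with $y\in V_u$, test whether $x\scon u$ and
$y\scon u$ in $G_Q[V_u]-F$. If so, return \textsc{true}.
\item If $x$ and $y$ lie in the same child $Q'$ of $Q$, return the answer of the oracle for
$G_Q[Q']$ on $x$, $y$ and $F\cap Q'$. Otherwise, return \textsc{false}.
\end{enumerate}

\begin{lemma}
The algorithm returns \textsc{true} if and only if $x\scon y$ in $G-F$.
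\end{lemma}
\begin{proof}
In Step~3 we have $F\not\subseteq Q'$ by the choice of $Q$, so the oracle receives at most $k-1$
failures. Since $F\cup\{x,y\}\subseteq Q$, we have $x\scon y$ in $G-F$ if and only if $x\scon y$
in $G_Q-F$. Steps~2 and~3 examine subgraphs of $G_Q-F$, so a positive answer is correct.
Conversely, let $x$ and $y$ lie in an SCC $K$ of $G_Q-F$. If $K$ meets $U_Q$, then
Lemma~\ref{lem:separator}(ii) gives $u\in K\cap\List_Q(x)$ with $K\subseteq V_u$, and Step~2
returns \textsc{true}. Otherwise $K$ lies in a child of $Q$, and Step~3 returns \textsc{true}.
\end{proof}

\paragraph*{Space and running time.}
Suppose that, on graphs with at most $n$ vertices, the $k$-FT-SSR-O uses $\alpha$ words per
vertex and has query time $q$, and that the $(k-1)$-FT-SC-O uses $\alpha'$ words per vertex and
has query time $q'$. At a node $Q$ we have $\sum_u|V_u|=O(k2^k|Q|)$. So the new oracle has
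\begin{equation}
\label{eq:reduction}
O\big((k2^k\alpha+\alpha')\log n\big)\ \text{words per vertex}
\qquad\text{and}\qquad
O\big(k2^k(q+k)\big)+q'\ \text{query time}.
\end{equation}
For $k=2$, the oracles of~\cite{Cho16,GIP20} make $\alpha,\alpha',q,q'$ constant, which proves
Theorem~\ref{thm:two}. For general $k$, Theorem~\ref{thm:ssr} gives $\alpha=2^{O(k^2)}\log^{2k}n$
and $q=2^{O(k^2)}$. The space and query bounds of Theorem~\ref{thm:main} then follow
from~\eqref{eq:reduction} by induction on $k$. The number of tree nodes and single-source oracles
is bounded by the space, which is $2^{O(k^2)}n^{O(1)}$, and the construction time follows.

\section{Single-source data structure for any number of failures}
\label{sec:ssr}

We now prove Theorem~\ref{thm:ssr}. Section~\ref{sec:entry} introduces the stronger queries that
we need for the induction, and shows how to answer them when a known cut splits the failures.
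Sections~\ref{sec:chain} and~\ref{sec:rooted} handle the case where the failures cut off the
target from a fixed vertex, and Section~\ref{sec:complete} reduces the general case to this one.

\subsection{Entry queries}
\label{sec:entry}

An \emph{instance} $I=(G,O,P,\Sigma)$ consists of a digraph $G$, a partition of its vertices into
\emph{outer} vertices $O$ and \emph{inner} vertices $P$ with no edge from $P$ to $O$, and a set
of \emph{sources} $\Sigma\subseteq O$. A \emph{query} is a pair $(t,F)$ with $F\subseteq P$,
$|F|\le k$ and $t\in P\setminus F$. An outer vertex is an \emph{entry} of $(t,F)$ if it has a
path to $t$ all of whose other vertices lie in $P\setminus F$.

\begin{definition}
An \emph{answer} to a query $(t,F)$ is a list $A$ of entries of $(t,F)$, possibly with
repetitions, that has the following property:
\begin{quote}
$(\star)$ For every $\sigma\in\Sigma$ and every $F'\subseteq O$ with $|F|+|F'|\le k$, if
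$\sigma$ reaches $t$ in $G-(F\cup F')$, then $\sigma$ reaches a vertex of $A$ in $G-F'$.
\end{quote}
An oracle of \emph{order} $j$ for $I$ returns an answer to every query with $|F|\le j$.
\end{definition}

A path that ends in $O$ lies entirely in $O$, so the path provided by $(\star)$ also avoids $F$.
To obtain a $k$-FT-SSR-O, we add to the input graph a vertex $\sigma$ and the edge $(\sigma,s)$,
set $O=\Sigma=\{\sigma\}$, and build an oracle of order $k$. Then $s$ reaches $t$ after the
failure of $F$ if and only if the answer to $(t,F)$ is nonempty. All the instances that we derive
from this one will have $O(k^2)$ sources, as we verify in Section~\ref{sec:complete}, and we
assume this bound from now on.

Let $\Ent(t)$ be the set of entries of $(t,\emptyset)$, and let
$\Rep(t)=\bigcup_{\sigma\in\Sigma}\beta_\sigma(\Ent(t))$, where $\beta_\sigma$ is computed in
$G$. Then $|\Rep(t)|=2^{O(k)}$. The last outer vertex on a path from a source to $t$ is in
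$\Ent(t)$, so Lemma~\ref{lem:rep}(i) implies the following.

\begin{observation}
\label{obs:base}
If all vertices of $\Rep(t)$ are entries of $(t,F)$, then $\Rep(t)$ is an answer to $(t,F)$. In
particular, the table of the sets $\Rep(t)$ is an oracle of order $0$ and size $2^{O(k)}|P|$.
\end{observation}

We derive new instances from $I$ by three operations.
\begin{description}
\item[Shortcutting.] For $Q\subseteq P$, let $I\sh{Q}=(G\sh{O\cup Q},O,Q,\Sigma)$. A query with
$F\cup\{t\}\subseteq Q$ has the same entries and the same answers in $I$ and in $I\sh{Q}$.
\item[Restricting.] A set $L\subseteq P$ is \emph{convex} if it contains every vertex that both
reaches $L$ and is reachable from $L$. In this case, the graph of $I|L$ is induced by $O$ and
the vertices that reach $L$. The vertices of $L$ are inner, all the others are outer, and the
sources do not change.
\item[Cutting.] For $C\subseteq P$ with $|C|\le k$, we obtain $I^C$ as follows. For every
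$c\in C$ we create an inner vertex $c^-$ and redirect to it all edges that enter $c$. Then $c$
becomes an outer vertex and a source. The number of inner vertices does not change. For
$u\in P\setminus C$ we write $u^-=u$.
\end{description}

\begin{lemma}
\label{lem:restrict}
Let $(t,F)$ be a query in $I$, let $L$ be a convex set that contains $t$, and let $A$ be an
answer to $(t,F\cap L)$ in $I|L$. Delete from $A$ the vertices of $F$, and replace every
remaining $u\in P$ by an answer to $(u,F)$ in $I$. The result is an answer to $(t,F)$ in $I$.
\end{lemma}
\begin{proof}
Every vertex of $A$ has a path to $t$ whose other vertices lie in $L\setminus F$, so the result
consists of entries. Let $\sigma$ reach $t$ in $G-(F\cup F')$, with $\sigma$ and $F'$ as in
$(\star)$. Every path to $t$ is present in $I|L$. Apply $(\star)$ in $I|L$, where the outer
failures are the vertices of $(F\cup F')\setminus L$ that belong to this instance. This gives
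$u\in A$ that $\sigma$ reaches in $G-(F\cup F')$. If $u\in O$ we are done, and otherwise we apply
$(\star)$ to the answer to $(u,F)$.
\end{proof}

\begin{lemma}
\label{lem:cut}
Let $C\subseteq P$ with $|C|\le k$.
\begin{enumerate}[(a)]
\item An answer to a query in $I^C$ contains all the entries of that query that lie in $C$.
\item Let $(t,F)$ be a query in $I$. Start with $Z=\{t\}$. For every $z$ that appears in $Z$,
compute an answer $A_z$ to $(z^-,F\setminus C)$ in $I^C$, and add $(A_z\cap C)\setminus F$ to
$Z$. In the end, the lists $A_z\cap O$, for $z\in Z$, together form an answer to $(t,F)$ in $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) In $I^C$, a vertex $c\in C$ is a source that reaches no other outer vertex. Apply $(\star)$
with $\sigma=c$ and $F'=\emptyset$.

(b) By induction, every $z\in Z$ reaches $t$ within $P\setminus F$, so the result consists of
entries. Consider a simple $\sigma\to t$ path in $G-(F\cup F')$, with $\sigma$ and $F'$ as in
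$(\star)$. Let $z_1,\dots,z_q=t$ be its vertices in $C\cup\{t\}$, in order. For $i<q$, the vertex
$z_i$ is an entry of $(z_{i+1}^-,F\setminus C)$ in $I^C$. So, by (a), all $z_i$ belong to $Z$. In
$I^C$, the source $\sigma$ reaches $z_1^-$ avoiding $F\cup F'$, and hence it reaches a vertex of
$A_{z_1}$ avoiding $F'$. This vertex is in $O$, because no edge of $I^C$ enters $C$.
\end{proof}

Now fix $j$ with $1\le j\le k$, and assume that we can build oracles of order $j-1$. Our goal is
to answer the queries with exactly $j$ failures, and until the final analysis we consider only
such queries. We may store oracles of order $j-1$ for derived instances. We refer to them as
\emph{sub-oracles}, and to a query to one of them as a \emph{call}. The \emph{weight} of a
collection of sub-oracles is the total number of inner vertices of their instances.

\begin{lemma}
\label{lem:split}
Let $P$ be partitioned into $X$, $C$ and $L$, where $|C|\le k$ and there is no edge from $L$ to
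$X$. With sub-oracles of weight $|P|$, we can answer every query $(t,F)$ such that
$F\not\subseteq X$ and $F\not\subseteq L$.
\end{lemma}
\begin{proof}
The inner vertices of $I^C$ are partitioned into $X$ and $L'=L\cup\{c^-:c\in C\}$, and no edge
goes from $L'$ to $X$. So both sets are convex, and we store sub-oracles for $I^C|X$ and
$I^C|L'$. Each of $X$ and $L'$ contains fewer than $j$ failures. By Lemma~\ref{lem:cut}(b), it is
enough to answer at most $k+1$ queries $(u,F\setminus C)$ in $I^C$, and for this we use
Lemma~\ref{lem:restrict}. If $u\in X$, one call to $I^C|X$ is enough, since this instance has the
same outer vertices as $I^C$. If $u\in L'$, we call $I^C|L'$, and then we call $I^C|X$ for every
reported vertex of $X\setminus F$.
\end{proof}

\subsection{Chains of cuts}
\label{sec:chain}

An instance is \emph{rooted} at $r\in O$ if $r\in\Ent(t)$ for all $t\in P$. In this subsection
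and the next, $I$ is rooted at $r$, we let $n=|P|$, and all cuts, regions and predecessor sets
refer to the graph $H=G[P\cup\{r\}]$. Thus $r$ reaches every vertex of $H$, and $r$ is an entry
of $(t,F)$ if and only if $r$ reaches $t$ in $H-F$. We first treat the queries that cut off from
$r$ both the target and a vertex $v$ that is known in advance.

\begin{lemma}
\label{lem:chain}
For every $v\in P$ there is a data structure, with sub-oracles of weight $O(kn\log n)$ and
$2^{O(k)}n\log n$ additional space, which on a query $(t,F)$ either returns an answer or gives
up. It gives up only if $r$ reaches $t$ or $v$ in $H-F$.
\end{lemma}
\begin{proof}
We write $D$ and $\Do$ for $D_{\{r\}}$ and $\Do_{\{r\}}$. A \emph{$v$-cut} is an
inclusion-minimal cut $C$ with $v\in D(C)$; for example, $\{v\}$ is a $v$-cut. Every vertex $c$
of a $v$-cut $C$ lies on a simple $r\to v$ path that meets $C$ only in $c$. The part of this path
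before $c$ avoids $D(C)$, and the rest lies in $D(C)$. Therefore:
\begin{quote}
$(\dagger)$ Every vertex outside $\Do(C)$ is reachable from $r$ by a path that avoids $\Do(C)$.
\end{quote}

\emph{The chain.} Consider $v$-cuts $C_1,\dots,C_p$ with $C_{i+1}\subseteq\Do(C_i)$ for all
$i<p$. By $(\dagger)$, we have $D(C_{i+1})\subseteq\Do(C_i)$. Define the \emph{blocks}
\[
B_0=P\setminus D(C_1),\qquad B_i=\Do(C_i)\setminus D(C_{i+1})\quad(0<i<p),\qquad B_p=\Do(C_p).
\]
The sets $B_0,C_1,B_1,\dots,C_p,B_p$ partition $P$, and $\Do(C_i)$ is the union of those that
follow $C_i$. If a block $B_i$ contains a $v$-cut $C$, then we can insert $C$ into the sequence
at this position. Indeed, if $i<p$, every vertex of $C_{i+1}$ reaches $v$ within $D(C_{i+1})$,
hence avoiding $C$, and so $C_{i+1}\subseteq\Do(C)$. We start with the single cut $\{v\}$ and
insert cuts, found by minimum cut computations, until no block contains a $v$-cut.

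\emph{The data structure.} Place $B_0,C_1,\dots,C_p,B_p$ in symmetric order at the nodes of a
balanced binary tree, with the blocks at the leaves. Let $Q_i$ be the union of the sets in the
subtree of $C_i$ and of the cuts at the ancestors of $C_i$. The inner vertices of $I\sh{Q_i}$ are
partitioned into $X_i=Q_i\cap\Do(C_i)$, $C_i$, and $L_i=Q_i\setminus D(C_i)$. There is no edge
from $L_i$ to $X_i$, since in $H-C_i$ the root reaches all of $L_i$ and none of $X_i$. We store
the structure of Lemma~\ref{lem:split} for this partition. The total weight is
$\sum_i|Q_i|=O((n+pk)\log n)=O(kn\log n)$. Furthermore, for every $t\in P$ and every cut $C$ at
an ancestor of the node of $t$ such that $t\in\Do(C)$, we store the answer $A(t,C)$ to
$(t,\emptyset)$ in $I^C$ that is given by Observation~\ref{obs:base}.

\emph{The query.} Find the nca of the nodes that contain the vertices of $F$. If it is a leaf,
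then $F$ contains no $v$-cut. So $r$ reaches $v$ in $H-F$, and we give up. Otherwise it is a cut
$C_i$. Then $F\subseteq Q_i$, and $F$ meets $C_i$ or both of its subtrees, so it is contained in
neither $X_i$ nor $L_i$. Hence we can answer $(u,F)$ for every $u\in Q_i\setminus F$. If
$t\in Q_i$, we are done.

If $t\notin Q_i$, then $t$ and $F$ lie in different subtrees of a proper ancestor $C$ of $C_i$,
which we find with another nca query. If $F\subseteq\Do(C)$ and $t\notin D(C)$, then $r$ reaches
$t$ in $H-F$ by $(\dagger)$, and we give up. Otherwise $t\in\Do(C)$ and $F\cap D(C)=\emptyset$.
Then $C\subseteq Q_i\setminus F$, and we return $A(t,C)$ after replacing each of its vertices
$c\in C$ by an answer to $(c,F)$.

The result consists of entries of $(t,F)$, because $\Pred(t,C)\subseteq\Do(C)$ contains no
failure. To verify $(\star)$, consider a $\sigma\to t$ path in $G-(F\cup F')$. If it avoids $C$,
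then $\sigma$ reaches a vertex of $A(t,C)\cap O$ in $G-F'$. Otherwise its last vertex $c$ in $C$
belongs to $A(t,C)$ by Lemma~\ref{lem:cut}(a), and we apply $(\star)$ to the answer to $(c,F)$.
\end{proof}

\subsection{A hierarchy of regions}
\label{sec:rooted}

We cannot afford the structure of Lemma~\ref{lem:chain} on the whole instance for every $v$.
Instead, we build it on large regions for few vertices, and on small regions for many vertices.
The next lemma makes this possible.

\begin{lemma}
\label{lem:net}
Let $r\in S\subseteq V(H)$ and $b>0$. In $2^{O(k)}n^{O(1)}$ time we can add at most $kn/b$
vertices to $S$, so that afterwards $|R_S(C)|\le b$ for every cut $C$.
\end{lemma}
\begin{proof}
Call a cut $C$ \emph{heavy} for $S$ if $|R_S(C)|>b$. The empty cut is not heavy, since $r$
reaches every vertex. While there is a heavy cut $C$ for $S$, we perform the following round. As
long as some cut $C'$ is heavy for $S\cup C$ and satisfies
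$R_{S\cup C}(C')\cap R_S(C)\ne\emptyset$, we replace $C$ by $C'$. Then we \emph{charge} the
region $R_S(C)$ and add $C$ to $S$. By Lemma~\ref{lem:closest}(b), both searches can be
restricted to closest cuts, and so they take $2^{O(k)}n^{O(1)}$ time.

Consider a replacement of $C$ by $C'$. By~\eqref{eq:mono}, $C'$ is heavy for $S$. Let $x$ lie in
both regions. The sets $C'$ and $\Pred(x,C')$ avoid $C$, so
$C'\subseteq\Pred(x,C)\subseteq\Do_S(C)$, and $D_S(C')\subseteq D_S(C)$. The last inclusion is
strict: a shortest path from $S$ to $C$ avoids $\Do_S(C)$, so its last vertex is not in
$D_S(C')$. Hence a round makes at most $n$ replacements.

Suppose that a round charges $R_S(C)$ and a later round charges $R_{S'}(C')$. Since
$S\cup C\subseteq S'$, we have $R_{S'}(C')\subseteq R_{S\cup C}(C')$. So $C'$ is heavy for
$S\cup C$. As the earlier round ended with $C$, the two charged regions are disjoint. Every
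charged region has more than $b$ vertices, so there are at most $n/b$ rounds.
\end{proof}

Let $h=\lfloor\log n\rfloor+1$ and $S_0=\{r\}$. For $i=1,\dots,h$, we obtain $S_i$ from
$S_{i-1}$ by Lemma~\ref{lem:net} with $b=n/2^i$, so that $|S_i\setminus S_{i-1}|\le k2^i$. A
\emph{cell} of level $i$ is a pair $(C,R)$, where $C$ is a closest cut for $S_i$ and
$R=R_{S_i}(C)\ne\emptyset$. We say that the cell \emph{contains} the vertices of $R$. A cell of
level $i$ contains at most $n/2^i$ vertices, so there is no cell of level $h$. By
Lemma~\ref{lem:closest}(d), a vertex is contained in at most $4^k$ cells of each level.

By~\eqref{eq:mono} and Lemma~\ref{lem:closest}(b), the region of a cell of level $i\ge1$ is a
subset of the region of some cell of level $i-1$. We choose one such cell as its parent. The
parent of the cells of level $0$ is an artificial cell of level $-1$ that contains all of $P$.
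This makes the cells a rooted tree. For a query $(t,F)$, we call a cell \emph{full} if it
contains $F\cup\{t\}$. The ancestors of a full cell are full.

\begin{lemma}
\label{lem:locate}
With $2^{O(k)}n\log n$ space, we can find a full cell of maximum level in $2^{O(k)}$ time.
\end{lemma}
\begin{proof}
For every vertex $f$ we store the cells that contain it, grouped by level, and a fusion tree on
their $O(4^k\log n)$ preorder numbers. For each of these cells we also store a deepest descendant
that contains $f$. Given a cell $\nu$, the deepest ancestor of $\nu$ that contains $f$ is the nca
of $\nu$ with its weak predecessor or its successor, in preorder, among the cells that contain
$f$. So we can find the deepest full ancestor of any cell in $O(k^2)$ time.

Let $\mu_0$ be the root. In round $a=1,2,\dots$ we list all the full cells whose level is one
more than that of $\mu_{a-1}$, by inspecting the cells of this level that contain $t$. If there
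are none, we return $\mu_{a-1}$. Otherwise, let $\nu_a$ be a deepest cell containing $t$ among
the descendants of the listed cells, and let $\mu_a$ be the deepest full ancestor of $\nu_a$.

Suppose that we compute $\mu_1,\dots,\mu_p$, with levels $i_1<\dots<i_p$. The cell $\mu_p$ was a
candidate for every $\nu_a$, so every $\nu_a$ has an ancestor of level $i_p$. These ancestors
contain $t$. They are also distinct: for $a<b$, the ancestor of $\nu_b$ at level $i_a+1$ is full,
whereas that of $\nu_a$ is not. Hence $p\le4^k$.
\end{proof}

Besides the structure of Lemma~\ref{lem:locate}, we store the following.
\begin{itemize}
\item For every cell $(C,R)$ of level $i\ge0$, a sub-oracle for $I^C|R$. The set $R$ is convex in
$I^C$ by Lemma~\ref{lem:layers}.
\item For every cell $(C,R)$ of level $i\ge0$ and every $v\in C\cup(R\cap S_{i+1})$, the
structure of Lemma~\ref{lem:chain} for $v$ and the instance $I\sh{R\cup C}$, which is rooted
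at $r$.
\item For every $t\in P$ and $1\le i\le h$, the set $T_i(t)=\beta_t(S_i)$, computed in $H^R$. By
Lemma~\ref{lem:rep}(i), if $\Pred(t,F)$ meets $S_i$, then it meets $T_i(t)$.
\end{itemize}
The sub-oracles of the first kind are used as follows.

\begin{lemma}
\label{lem:descend}
Given a query $(t,F)$ and a cell $(C,R)$ with $t\in R$ and $F\not\subseteq R$, we can either
return an answer or give up, so that we give up only if $C$ meets $\Pred(t,F)$.
\end{lemma}
\begin{proof}
Let $S=S_i$, where $i$ is the level of the cell. We describe a procedure
$\textsc{Expand}(u,C')$, for $C'\subseteq C$ and $u\in R_S(C')\setminus F$, that computes an
answer to $(u,F\setminus C)$ in $I^C$ unless it gives up. By Lemmas~\ref{lem:closest}(a)
and~\ref{lem:layers}, $(C',R_S(C'))$ is a cell, its region is convex in $I^C$, and the instance
$I^C|R_S(C')$ differs from $I^{C'}|R_S(C')$ only by the isolated outer vertices $C\setminus C'$.
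So the sub-oracle of this cell answers queries in $I^C|R_S(C')$.

$\textsc{Expand}(u,C')$ calls this sub-oracle on $(u,F\cap R_S(C'))$, and deletes the vertices of
$F\setminus C$ from the result. By Lemma~\ref{lem:layers}, every remaining vertex
$u'\notin O\cup C$ lies in $R_S(C'')$ for a unique $C''\subsetneq C'$. If
$D_S(C')\setminus D_S(C'')$ contains no failure, we give up altogether. Otherwise we replace $u'$
by $\textsc{Expand}(u',C'')$. By Lemma~\ref{lem:layers} again, we can find $C''$ and perform the
test in $2^{O(k)}$ time, by inspecting the cells of level $i$ that contain $u'$ or a failed
vertex. The result is an answer by Lemma~\ref{lem:restrict}.

We run $\textsc{Expand}(t,C)$. Every call has fewer than $j$ failures: the first one because
$F\not\subseteq R$, and the others because some failure lies outside $D_S(C'')$. If the final
list contains a vertex of $C\setminus F$, we give up. Otherwise its vertices in $O$ form an
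answer to $(t,F)$ in $I$, by Lemma~\ref{lem:cut}(b).

Let $Y=\Pred(t,F)$. By induction, every reported vertex of $P\setminus F$ belongs to $Y$. So if
we give up at the end, then $C$ meets $Y$. Suppose that we give up in $\textsc{Expand}(u,C')$
because of $C''$, and let $c\in C'\setminus C''$. There is a $c\to u$ path whose other vertices
lie in $\Do_S(C')$. This path avoids $C''$, and $c\notin D_S(C'')$ by
Lemma~\ref{lem:closest}(a). Hence the whole path lies in $D_S(C')\setminus D_S(C'')$ and contains
no failure. As $u\in Y$, we get $c\in Y$.
\end{proof}

\paragraph*{Answering a query.}
We perform the following steps, and stop as soon as one of them produces an answer.
\begin{enumerate}
\item Find a full cell of maximum level $i$.
\item If $i\ge0$, let $(C,R)$ be this cell. Query the structure of Lemma~\ref{lem:chain} stored
for this cell and $v$, for every $v\in C$ and for every
$v\in R\cap S_{i+1}\cap(F\cup T_{i+1}(t))$.
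\item Apply Lemma~\ref{lem:descend} to every cell of level $i+1$ that contains $t$. (None of them
is full.)
\item Report that $r$ is an entry of $(t,F)$.
\end{enumerate}

\begin{lemma}
\label{lem:rooted}
For an instance rooted at $r$, this algorithm either returns an answer to $(t,F)$ or correctly
reports that $r$ is an entry of $(t,F)$. The weight of the sub-oracles and the additional space
are both $2^{O(k)}n\log^2n$.
\end{lemma}
\begin{proof}
Let $Y=\Pred(t,F)$. We assume that $r\notin Y$ and that Step~2 produces no answer, and we show
that Step~3 does. We claim that $Y\cup F$ is disjoint from $S_{i+1}$. This is clear for $i=-1$,
so let $i\ge0$.

By Lemma~\ref{lem:chain}, every vertex $v$ tried in Step~2 is reachable from $r$ in $H-F$. So no
such vertex is in $Y\cup F$. In particular $C\cap Y=\emptyset$, which gives
$Y\subseteq\Pred(t,C)\subseteq\Do_{S_i}(C)$. Suppose that some $y\in Y$ is not in $R$. By
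Lemma~\ref{lem:layers}, $y\in R_{S_i}(C')$ for some $C'\subsetneq C$, and $\Do_{S_i}(C')$ is
disjoint from $R$. The cut $C'$ is nonempty, because $r$ reaches $y$. Any $c\in C'$ has a path to
$y$ whose other vertices lie in $\Do_{S_i}(C')$. Since $F\subseteq R$, this path avoids $F$, and
we get the contradiction $c\in Y$. Therefore $Y\cup F\subseteq R$. Now a vertex of
$F\cap S_{i+1}$ would have been tried in Step~2. If $Y$ met $S_{i+1}$, then it would contain a
vertex of $T_{i+1}(t)$, which would also have been tried. This proves the claim.

By Lemma~\ref{lem:closest}(c), some cell of level $i+1$ contains $t$ and has a cut that is
disjoint from $Y$. For this cell, Lemma~\ref{lem:descend} returns an answer.

For the size, fix a level $i$. Its regions have total size at most $4^kn$, which bounds the
weight of the sub-oracles of the first kind. We have $|R\cup C|\le(k+1)|R|$ for every cell. So
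the instances to which we apply Lemma~\ref{lem:chain} with $v\in C$ have at most $k(k+1)4^kn$
inner vertices in total. A vertex $v\in R\cap S_{i+1}$ is one of the at most $k2^{i+1}$ vertices
of $S_{i+1}\setminus S_i$, and it lies in at most $4^k$ cells of level $i$. So the remaining
instances have at most
\[
k2^{i+1}\cdot4^k\cdot(k+1)\,n/2^i=2^{O(k)}n
\]
inner vertices in total. Lemma~\ref{lem:chain} contributes a factor of $2^{O(k)}\log n$, and
there are $O(\log n)$ levels.
\end{proof}

\subsection{The complete data structure}
\label{sec:complete}

Let $I$ be an arbitrary instance. For $r\in O$, let $W_r=\{t\in P: r\in\Rep(t)\}$. These sets
have total size $2^{O(k)}|P|$. The following lemma is the reason why we need consistent
representatives.

\begin{lemma}
\label{lem:convex}
If $u\in P$ reaches a vertex of $W_r$ and $r\in\Ent(u)$, then $u\in W_r$. In particular, $W_r$ is
convex.
\end{lemma}
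\begin{proof}
Let $u$ reach $t\in W_r$. Then $\Ent(u)\subseteq\Ent(t)$, and $r\in\beta_\sigma(\Ent(t))$ for
some source $\sigma$. Lemma~\ref{lem:rep}(ii) gives $r\in\beta_\sigma(\Ent(u))$. For convexity,
note that $r\in\Ent(u)$ for every $u$ that is reachable from $W_r$.
\end{proof}

The oracle of order $j$ for $I$ stores the sets $\Rep(t)$ and a sub-oracle for $I$ itself, which
also takes care of the queries with fewer than $j$ failures. For every nonempty $W_r$, it stores
a sub-oracle for $I|W_r$ and the structure of Lemma~\ref{lem:rooted} for the instance
$I\sh{W_r}$, which is rooted at $r$.

\paragraph*{Answering a query.}
Given $(t,F)$ with $|F|=j$, we process the vertices $r\in\Rep(t)$ one by one. There are three
cases.

\paragraph*{Case 1: $F$ is disjoint from $W_r$.}
By Lemma~\ref{lem:convex}, a path that witnesses $r\in\Ent(t)$ has all its inner vertices in
$W_r$. So $r$ is an entry of $(t,F)$, and we continue with the next vertex.

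\paragraph*{Case 2: $F$ is contained in $W_r$.}
We apply Lemma~\ref{lem:rooted} to $I\sh{W_r}$. If we get an answer, we return it. Otherwise $r$
is an entry of $(t,F)$, and we continue with the next vertex.

\paragraph*{Case 3: $F$ has vertices both inside and outside $W_r$.}
We call the sub-oracle for $I|W_r$ on $(t,F\cap W_r)$. A reported vertex $u\in P\setminus F$
reaches $W_r$ and lies outside it, so by convexity no vertex of $W_r$ reaches $u$. Hence an
answer to $(u,F\setminus W_r)$, which we get from the sub-oracle for $I$, is also an answer to
$(u,F)$. We return the answer to $(t,F)$ that is given by Lemma~\ref{lem:restrict}.

\medskip
If we process all of $\Rep(t)$ without returning, then all its vertices are entries of $(t,F)$.
We then return $\Rep(t)$, which is an answer by Observation~\ref{obs:base}. This completes the
construction of the oracle of order $j$, and the proof of its correctness.

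\paragraph*{Space and construction time.}
Let $n$ again be the number of vertices of the input graph. The instance of a sub-oracle is
obtained from that of its parent by shortcutting, restricting, and at most one cutting operation.
The recursion has depth $k$, so the instance of every oracle has at most $n$ inner vertices, at
most $k^2+1$ sources, and at most $n+k^2+1$ vertices in total. The graphs of the instances are
needed only during the construction. We do not store them, and we omit the instances without
inner vertices.

By Lemma~\ref{lem:rooted}, there is $\gamma=2^{O(k)}\log^2n$ such that an oracle of positive
order with $n'$ inner vertices has sub-oracles of weight at most $\gamma n'$, and uses at most
$\gamma n'$ additional space. An oracle of order $0$ uses $2^{O(k)}n'$ space. So the total space
is at most
\[
(\gamma+\gamma^2+\dots+\gamma^k)\,n+2^{O(k)}\gamma^kn=2^{O(k^2)}n\log^{2k}n.
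\]
This is $2^{O(k^2)}n^{O(1)}$, and it also bounds the number of oracles. Apart from its
sub-oracles, each of them is built in $2^{O(k)}n^{O(1)}$ time. Hence the construction takes
$2^{O(k^2)}n^{O(1)}$ time.

\paragraph*{Query time.}
Let $q_j$ be the maximum time that any of these oracles spends on a query with $j$ failures. It
also bounds the length of the answer. The calls made for such a query form $2^{O(k)}$ trees, in
which every vertex reported by a call causes at most one child call. The remaining work is
$2^{O(k)}$ for the query itself, for every call, and for every reported vertex. If
$a_1,\dots,a_p$ are the numbers of failures in the calls along a root-to-leaf path, then
\begin{equation}
\label{eq:budget}
a_1,\dots,a_p<j\qquad\text{and}\qquad\sum_{i<p}\max\{a_i,1\}+a_p\le j.
\end{equation}
Indeed, calls are made in three places. In Lemma~\ref{lem:split} and in Case~3 we have $p\le2$,
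and the two calls use disjoint proper subsets of $F$. In Lemma~\ref{lem:descend}, the calls
correspond to cuts $C_1\supsetneq\dots\supsetneq C_p$. For $i<p$, the set
$D_S(C_i)\setminus D_S(C_{i+1})$ contains the region $R_S(C_i)$, and it contains at least one
failure. These sets are disjoint from each other and from $R_S(C_p)$.

Choose $\Lambda=2^{O(k)}$ large enough, and let $\theta_j=\Lambda q_j$. By induction on its
height, a tree of calls takes time at most the maximum of $\prod_i\theta_{a_i}$ over its
root-to-leaf paths. Thus $\theta_0\le\Lambda^2$ and
$\theta_j\le\Lambda^2\max\prod_i\theta_{a_i}$, where the maximum is over the sequences that
satisfy~\eqref{eq:budget}. We show by induction that $\theta_j\le(\Lambda^2)^{5j-2}$ for $j\ge1$.
Suppose that a sequence has $y$ positive terms, with sum $a$. By~\eqref{eq:budget} it has at most
$j-a+1$ terms equal to zero. So the exponent of $\Lambda^2$ is at most
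\[
1+(j-a+1)+(5a-2y)=j+2+4a-2y.
\]
If $y\le1$, then $a\le j-1$. If $y\ge2$, we use $a\le j$. In both cases the exponent is at most
$5j-2$. Hence every query takes $2^{O(k^2)}$ time. This proves Theorem~\ref{thm:ssr}, and with it
Theorem~\ref{thm:main}.

\section{Concluding remarks}

For every fixed number of failures, our oracles have optimal query time and near-linear size. An
exponential dependence of the size on $k$ cannot be avoided, as the example of~\cite{BCR18}
shows. Take a complete binary out-tree of height $k$, an arbitrary set of edges from its leaves
to the remaining vertices, and an edge from each remaining vertex to the root. If we fail the $k$
siblings of the vertices on the path to a leaf $x$, then a remaining vertex $y$ is strongly
connected with the root exactly when $(x,y)$ is an edge. So $\Omega(2^kn)$ bits are necessary
when $n\ge2^{k+2}$.

We do not know whether the logarithmic factors can be removed. The space in
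Theorem~\ref{thm:two} matches the number of edges that a preserver may need~\cite{LF26}, but this
does not rule out an oracle of $O(n)$ words. For general $k$, a first step would be to make the
exponent of $\log n$ independent of $k$. Finally, we have not tried to optimize the construction
time, and we have not implemented the oracles. It would be interesting to compare the oracle of
Theorem~\ref{thm:two} with the heuristics of~\cite{GKT23} in practice.

\end{document}
```

The bibliography below replaces the empty `thebibliography` environment above.

```latex
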